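# Braid index along Conway spheres: mutation invariance and a formula for all Montesinos links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the braid index and the arc index of every link are invariant under Conway mutation. We also give a closed formula for the braid index of every oriented Montesinos link, alternating or not. In particular, we prove the conjecture of Diao, Ernst and Hetyei on the remaining pretzel links. The lower bounds come from convex surface theory and are exact even when the Morton–Franks–Williams inequality is not.

## 1. Introduction

Links are oriented, and $L^*$ is the mirror image of $L$. We write $b(L)$ for the braid index and $\operatorname{arc}(L)$ for the arc index. The maximal self-linking and Thurston–Bennequin numbers are $\overline{sl}(L)$ and $\overline{tb}(L)$.

### Previous results

Murasugi [Mu] computed the braid index of two-bridge links. Diao, Ernst, Hetyei and Liu [DEHL] computed it for alternating Montesinos links. Diao, Ernst and Hetyei [DEH1, DEH2] then treated non-alternating pretzel links. For one infinite class they could only narrow the braid index to two values, and they conjectured that the larger is correct. They note that very little is known about other non-alternating Montesinos links. These computations rely on the Morton–Franks–Williams (MFW) inequality, which is already strict for the Montesinos knot $9_{42}$.

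The formulas of [DEH1] do not depend on the order of the strips, which is an instance of mutation invariance. Whether mutation preserves the braid index or the arc index in general is recorded as open by Jin and Lee [JL]. For the arc index it was known for alternating links, some semi-alternating links and some families of Montesinos knots; see [JL].

### New results

A *mutation* rotates a Conway tangle by $\pi$ about a coordinate axis. The orientation of the whole tangle is reversed if that is needed to match the ends.

**Theorem A.** Mutant links have the same $\overline{sl}$, the same $\overline{tb}$, the same braid index and the same arc index.

The second theorem needs some notation. Slopes on the boundary of a tangle are normalized so that a disc with boundary slope $r$ separates the strings of the rational tangle $[r]$. For an integer $m$, the tangle $[m]$ has $m$ right-handed horizontal half twists. Slope $\infty$ separates the left ends from the right ends.

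Slopes $p/q$ fall into three *classes* according to $(p,q) \bmod 2$, represented by $0,1,\infty$. Two slopes are *neighbours* if $|pq'-p'q|=1$. A non-integer rational $x$ has exactly two neighbours of smaller denominator, denoted $x^-<x^+$.

Let $L=N(T_1+\dots+T_n)$, with $n\ge3$, be the numerator closure of a sum of tangles. The curves separating the incoming ends of $T_k$ from its outgoing ends have slopes forming one class $\pi_k$. We call $L$ *parallel* or *antiparallel* according to the directions of the two strands joining consecutive tangles. In the parallel case every $\pi_k$ is the class of $\infty$. In the antiparallel case none is.

A **configuration** of denominator $t\ge1$ is a tuple $(\rho_1,\dots,\rho_n)$, with $\rho_k=a_k/t\in\pi_k$ in lowest terms, such that

$$\sum_k a_k=n-2,\qquad a_k\equiv1\pmod t\ \text{ for all but at most two }k.$$

In the parallel case we also admit $(\infty,\dots,\infty)$, with $t=0$.

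Now let $L=M(r_1,\dots,r_n)=N([r_1]+\dots+[r_n])$ with $r_k\in\mathbb Q\setminus\mathbb Z$. Integer twists can be absorbed into the $r_k$, so this covers every Montesinos link other than two-bridge links and their sums. Define the following.

- $\delta_k$ is the number of non-integer rationals $x\in\pi_k$ with $x^-<r_k<x^+$.
- In the antiparallel case, $m_k$ is the unique integer in $\pi_k$ with $|r_k-m_k|<1$, and $m=\sum m_k$.
- A configuration with $t\ge2$ is **resonant** if $\rho_k^-\le r_k<\rho_k^+$ for every $k$. The number of resonant configurations is $g(L)$.

Resonance forces $t-1<1/(r_k-\lfloor r_k\rfloor)$ for some $k$, so $g(L)$ is finite. To get $g(L^*)$, replace each $r_k$ by $-r_k$.

**Theorem B.** For every orientation of $L=M(r_1,\dots,r_n)$, $n\ge3$,

$$b(L)=\sum_k\delta_k-g(L)-g(L^*)+\begin{cases}2&\text{if $L$ is parallel,}\\[2pt] \max\left\{n,\ 1+\tfrac{n+|m|}{2}\right\}&\text{if $L$ is antiparallel.}\end{cases}$$

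For example, $9_{42}=M(\frac25,\frac13,-\frac12)$ has $m=1$, $\sum\delta_k=1$ and no resonance. So $b=4$, whereas MFW gives only 3. The knot $10_{136}=M(\frac25,\frac25,-\frac12)$ has $m=1$, $\sum\delta_k=2$ and one resonant configuration, $(\frac13,\frac13,-\frac13)$. So again $b=4$.

**Corollary C.** In the notation of [DEH2], let $L\in P_3(\mu;-(\mu+1)\mid2\alpha_1,\dots,2\alpha_\kappa;0)$ with $\mu\ge2$ and $\kappa\ge1$. Then $b(L)=2+\sum\alpha_j$ if $\min\alpha_j\le\mu$, and $b(L)=1+\sum\alpha_j$ otherwise.

Every case left open in [DEH2] is, up to isotopy and mirror image, one of these links with $1<\min\alpha_j\le\mu$. So their conjecture holds, and the braid index of every pretzel link is determined.

### Method

We prove a formula for $\overline{sl}$ of a sum of arbitrary tangles (Theorem 4). Cutting along convex spheres follows Etnyre and Honda's treatment of connected sums [EH2]. Maximizing $tb$ of an auxiliary unknot follows Etnyre, Ng and Vértesi [ENV]. The main new step is Proposition 3, which uses White's theorem on empty lattice tetrahedra to restrict how convex discs can share a boundary.

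## 2. Results we use

We work in the standard contact sphere $(S^3,\xi)$. Transverse links are positively transverse.

**Bennequin's inequality** [Be]. If a transverse or Legendrian link bounds a Seifert surface $F$, then its $sl$, respectively its $tb$, is at most $-\chi(F)$.

**The Dynnikov–Prasolov formulas.**

$$2b(L)=-\overline{sl}(L)-\overline{sl}(L^*),\qquad \operatorname{arc}(L)=-\overline{tb}(L)-\overline{tb}(L^*).\tag{1}$$

The second is in [DP]. The first combines two facts. Every transverse link is transversely isotopic to a closed braid, for which $sl$ is the writhe minus the number of strands [Be]. Minimal braids maximize this quantity, by the generalized Jones conjecture, proved in [DP, LM].

**The MFW inequality** [FW, Mo]. Normalize the HOMFLY-PT polynomial by $v^{-1}P_+-vP_-=zP_0$ and $P(\text{unknot})=1$. Then $\overline{sl}(L)\le\min\deg_vP(L)-1$.

**Convex surfaces.** We use genericity, flexibility, Legendrian realization, edge rounding and Giroux's tightness criterion [Gi, Ho]. We also use destabilization along a boundary-parallel dividing arc [EH1]. Two tight balls glued along matching convex boundaries give the standard contact sphere [El].

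**Ribbons** [BI]. The ribbon $R$ of a Legendrian graph is a thin surface containing the graph and tangent to $\xi$ along it. Its boundary is a transverse link with $sl(\partial R)=-\chi(R)$.

**White's theorem** [Wh, MS]. Let $a_1,a_2,a_3$ be coprime to $t$. Suppose that for every $0<\ell<t$ the least positive residues of $\ell a_1,\ell a_2,\ell a_3$ modulo $t$ have sum greater than $t$. Then two of the $a_i$ sum to $0$ modulo $t$.

Finally, the mapping class group of the four-punctured sphere acts on slopes through a surjection onto $PSL_2(\mathbb Z)$. The kernel consists of the identity and the three mutation rotations.

## 3. Cutting, gluing and mutation

Let $L$ be transverse or Legendrian. Let a surface $S$ meet $L$ transversely in a set $P$ of *punctures*. We call $S$ **adapted** if some contact vector field near $S$ is transverse to $S$ and tangent to $L$.

In flow coordinates the contact form is then $\beta+u\,dz$, independent of $z$, and $L$ is vertical. The dividing set is $\Gamma=\{u=0\}$, and the positive region is $\{u>0\}$. If $L$ is Legendrian, then $P\subset\Gamma$. If $L$ is transverse, the sign of $u$ at a puncture records the direction in which $L$ crosses $S$.

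**Lemma 1.** A sphere transverse to $L$ can be made adapted by a small isotopy through spheres transverse to $L$. For transverse $L$, the same holds for a disc whose Legendrian boundary misses $L$ and has a standard collar. Legendrian realization on such a surface can be performed away from $L$.

*Proof.* Whether a contact vector field is transverse to $S$ depends only on the restriction $u$ of its Hamiltonian to $S$. The condition is $u\,d\beta+\beta\wedge du\ne0$.

Suppose $L$ is Legendrian. Generically the characteristic foliation is Morse–Smale, and the punctures lie on distinct leaves crossing $\Gamma$. Slide $\Gamma$ along these leaves until it contains $P$. Extend the corresponding $u$ to a Hamiltonian vanishing on $L$. Its vector field is tangent to $L$.

Suppose $L$ is transverse. Near each puncture choose coordinates in which the contact form is $dz+r^2d\theta$ and $L=\{r=0\}$. Make $S=\{z=0\}$ there, and perturb $S$ elsewhere to be convex. Since $\beta$ vanishes at the puncture, we may make $u$ constant on a smaller disc. Extend $u$ constantly near that disc. The vector field is then tangent to $L$.

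For the last assertion, cut off the Hamiltonian using a function of $z$ near the punctures. This gives an invariant neighbourhood $S\times\mathbb R$ meeting $L$ in $P\times\mathbb R$. In Legendrian realization we may leave the foliation unchanged near $P$. The Moser vector field then vanishes near $P\times\mathbb R$. ∎

A **contact tangle** is a transverse or Legendrian Conway tangle in a tight ball with adapted boundary. Its dividing set is a single curve.

Write $S^3=B\cup_SB'$, and coorient $S$ from $B$ to $B'$. Contact tangles of the same kind in $B$ or $B'$ are *compatible* if their orientations at $P$ agree and their positive regions agree after an isotopy of $S$ fixing $P$. Let $\lambda$ denote $sl$ in the transverse case and $tb$ in the Legendrian case.

**Lemma 2.** Compatible contact tangles $\mathcal A\subset B$ and $\mathcal C\subset B'$ can be glued to give a link in the standard contact sphere, with a well-defined invariant $\lambda(\mathcal A,\mathcal C)$. For compatible $\mathcal A,\mathcal A'$, the difference $\lambda(\mathcal A,\mathcal C)-\lambda(\mathcal A',\mathcal C)$ is independent of $\mathcal C$.

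*Proof.* The two boundary germs define invariant contact forms on $S\times\mathbb R$. Invariant forms with the same positive region are joined by a path of such forms [Gi]. So our two forms are joined by a path $\alpha_s=\beta_s+u_s\,dz$ in which the sign of $u_s$ at each puncture (positive, negative or zero) is constant.

If $s=s(z)$ varies slowly enough, then $\alpha_{s(z)}$ is a contact form on a long collar. The vertical strands over $P$ are transverse or Legendrian, as required. Every level sphere is convex with connected dividing set, so attaching this collar to a tight ball keeps it tight. Inserting it between $\mathcal A$ and $\mathcal C$ therefore gives the standard sphere.

The invariant $\lambda$ is the linking number of the link with a push-off. For $tb$ we use the contact framing. For $sl$ we use a nowhere-zero section of $\xi$. Such a section can be prescribed on the cutting spheres, because $\xi$ is trivial on each piece and $\pi_2(S^1)=0$. Counting crossings in a diagram now expresses $\lambda$ as a sum of contributions from the two balls and the collar.

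Collar contributions add under concatenation of paths and change sign under reversal. A loop contributes zero: otherwise, inserting it or its inverse repeatedly would make $\lambda$ unbounded above in a fixed link type, contradicting Bennequin's inequality. Hence $\lambda(\mathcal A,\mathcal C)$ is well defined.

Routing all paths through one fixed form writes $\lambda(\mathcal A,\mathcal C)$ as a function of $\mathcal A$ plus a function of $\mathcal C$. This proves the last assertion. ∎

**Proof of Theorem A.** Take a transverse or Legendrian representative maximizing $\lambda$. By Lemma 1, the mutation sphere can be taken to cut it into contact tangles $\mathcal A$ and $\mathcal C$. Let $\tau$ be the rotation.

The curve $\tau(\Gamma)$ is isotopic to $\Gamma$ relative to $P$. In the transverse case this holds because $\tau$ preserves every slope. In the Legendrian case, $\Gamma$ is the image under a mapping class of the round circle through the four punctures. All three rotations preserve that circle, and together with the identity they form a normal subgroup. So the claim holds here too.

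Define $\tau\mathcal A$ and $\tau\mathcal C$ by rotating, with two adjustments. Reverse the strings if $\tau$ exchanges incoming and outgoing ends. Reverse the coorientation of $\xi$ if $\tau$ exchanges the sides of $\Gamma$. In the transverse case these reversals occur together, so the strings remain positively transverse.

All four contact tangles are compatible, and applying $\tau$ to both halves of a link preserves $\lambda$. By Lemma 2,

$$\lambda(\tau\mathcal A,\mathcal C)-\lambda(\mathcal A,\mathcal C)=\lambda(\tau\mathcal A,\tau\mathcal C)-\lambda(\mathcal A,\tau\mathcal C)=\lambda(\mathcal A,\mathcal C)-\lambda(\tau\mathcal A,\mathcal C).$$

The difference is therefore zero. So mutation cannot decrease $\overline{sl}$ or $\overline{tb}$, and since it is an involution it preserves both. Mirror images of mutants are mutants, so (1) finishes the proof. ∎

## 4. Convex discs with a common boundary

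Let $U$ be a Legendrian unknot with $tb(U)=-t$. It has a neighbourhood $(\mathbb R/2t\mathbb Z)\times D^2$, with coordinate $x$ on the first factor and polar angle $\pi\phi$ on the second, in which $\xi$ is spanned by $\partial_x$ and the constant direction of angle $\pi x$. The annuli $\phi=\text{const}$ give the Seifert framing.

A **book** is a family of convex discs $D_1,\dots,D_n=D_0$, called *pages*, with boundary $U$ and disjoint interiors. We require $D_k=\{\phi=\phi_k\}$ near $U$, where $\phi_0<\dots<\phi_n=\phi_0+2$. The ball between $D_{k-1}$ and $D_k$ is the $k$th *wedge*.

The page $D_k$ is tangent to $\xi$ along rays starting at the $2t$ *marked points* $x\in\phi_k+\mathbb Z$. Its dividing set consists of $t$ chords, whose ends alternate with the marked points.

Call a page **striped** if its chords are parallel. Its two outermost regions then contain marked points $p_k$ and $p_k+t$. Each other region contains a pair of marked points $x$ and $2p_k-x$.

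For a book of striped pages, choose real lifts $p_k$ with $p_n=p_0$, and put

$$a_k=p_k-p_{k-1}-(\phi_k-\phi_{k-1})+1\in\mathbb Z.\tag{2}$$

Then $\sum a_k=n-2$. Rounding the edge of the $k$th wedge joins the marked point $x$ of $D_{k-1}$ to the marked point $x+\phi_k-\phi_{k-1}-1$ of $D_k$. The resulting convex sphere has $\gcd(a_k,t)$ dividing curves. By tightness, $\gcd(a_k,t)=1$.

**Proposition 3.** In a book of striped pages, $a_k\equiv1\pmod t$ for all but at most two $k$.

*Proof.* Suppose not. Then $t\ge3$. We construct a ribbon that violates Bennequin's inequality.

**Step 1: reduction to three pages.** Deleting a page merges two wedges and adds their numbers $j_k=a_k-1$. Merge every wedge with $j_k\equiv0$ into an adjacent one. At least three wedges remain, all with $j_k\not\equiv0$, and $\sum j_k=-2$.

If $j_1+j_2\not\equiv-2$, group the wedges as $j_1\mid j_2\mid\text{rest}$. Otherwise group them as $j_1+j_2\mid j_3\mid\text{rest}$, with sums congruent to $-2,j_3,-j_3$. In either case we obtain a three-page book with every $a_k\not\equiv1$.

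Since $a_1+a_2+a_3=1$, no two of the $a_k$ sum to $0$ modulo $t$. White's theorem gives $0<\ell<t$ such that the least positive residues $w_k$ of $\ell a_k$ have sum at most $t$. This sum is congruent to $\ell$, so it equals $\ell$.

Renumber cyclically so that both wedges adjacent to $D_1$ have angle less than $\pi$. Then

$$W:=w_1+w_2<\ell<t.\tag{3}$$

Normalize $\phi_1=p_1=0$. Write $\phi_2=1-\eta_2$ and $\phi_0=-1+\eta_0$, with $0<\eta_0,\eta_2<1$. Give the *label* $x\in\mathbb Z/2t$ to the marked points $x$ on $D_1$, $x-\eta_2$ on $D_2$, and $x+\eta_0$ on $D_0$. By (2), the regions of the pages pair the labels as follows:

$$D_1:\ x\leftrightarrow-x,\qquad D_2:\ x\leftrightarrow2a_2-x,\qquad D_0:\ x\leftrightarrow-2a_1-x.$$

Fixed labels correspond to outermost regions.

**Step 2: a chain of regions.** Let $d=\gcd(w_1,w_2)$. If $w_1/d$ is odd, set $(x_0,h_0)=(a_2,w_2)$. Otherwise $w_2/d$ is odd, and we set $(x_0,h_0)=(-a_1,-w_1)$. In both cases $d\mid h_0$ and $t\mid h_0-\ell x_0$.

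Consider the pairs $(x,h)\in(\mathbb Z/2t)\times\mathbb Z$ satisfying

$$|h|<W,\qquad h\equiv h_0\pmod{2d},\qquad h-\ell x\equiv h_0-\ell x_0\pmod{2t}.$$

For these pairs $x$ determines $h$, and the choice of $h_0$ ensures $h\ne w_2-w_1$. Call $x$ *high* if $h>w_2-w_1$, and *low* otherwise. This finite set carries two involutions:

$$\iota(x,h)=(-x,-h),\qquad \jmath(x,h)=\begin{cases}(2a_2-x,\ 2w_2-h)&x\text{ high},\\(-2a_1-x,\ -2w_1-h)&x\text{ low}.\end{cases}$$

The map $\jmath$ preserves the sets of high and low labels, and fixes $(x_0,h_0)$. So the orbit $X$ of this pair is a path, with steps alternating between $\iota$ and $\jmath$ and a fixed point at each end.

All labels in $X$ have the same parity. Both high and low labels occur, since otherwise $\jmath\iota$ would change $h$ by a nonzero constant on $X$.

If $x,x+2\in X$, then $h(x+2)-h(x)$ is congruent to $2\ell$ modulo $2t$ and has absolute value less than $2W$. By (3) it is negative. Hence

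$$\text{there is no low }x\in X\text{ for which }x+2\in X\text{ is high.}\tag{4}$$

**Step 3: an embedded surface.** By flexibility, we may assume that each non-outermost region contains an arc of singular points joining its two marked points. Call this arc its *core*. The core of an outermost region is a short piece of its singular ray.

Cut each page along the cores whose labels have parity opposite to that of $X$. Call the pieces *cells*. Each cell contains one uncut region. It meets $U$ in intervals of length 2 centred at the marked points of that region.

Let $\Sigma\subset S^3$ be the union of the closed cells of $D_1$ with labels in $X$, those of $D_2$ with high labels in $X$, and those of $D_0$ with low labels in $X$. A label $x\in X$ contributes the interval $[x-1,x+1]$ on $D_1$. It also contributes the same interval shifted by $-\eta_2$ on $D_2$, or by $+\eta_0$ on $D_0$.

By (4), the intervals on $D_0$ are disjoint from those on $D_2$. So at most two sheets meet at any point of $U$, and $\Sigma$ is an embedded surface with corners. Its boundary is nonempty, because it contains some but not all cells of $D_2$.

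Let $G\subset\Sigma$ be the Legendrian graph made of the cores bounding these cells and, for each $x\in X$, the two segments forming the symmetric difference of its two intervals. The complement $\Sigma\setminus G$ consists of the cells joined in a chain along the path $X$. It is therefore an open disc. Thus a regular neighbourhood $R$ of $G$ in $\Sigma$ is $\Sigma$ with one disc removed.

**Step 4: the contradiction.** Along each core, $\Sigma$ is tangent to $\xi$. Along a segment of $G\cap U$ associated with $D_2$, the direction of $\xi$ turns from angle $\pi\phi_2$ to angle $\pi$, modulo $\pi$. It never contains the bisector of the wedge between $D_1$ and $D_2$. That bisector is also transverse to both pages and to their rounding. The same holds for $D_0$.

These directions extend to a line field along $G$ transverse to both $\xi$ and $\Sigma$. Pushing along it shows that $R$ is isotopic to the ribbon of $G$. So the link type $\partial R$ has a transverse representative with $sl=-\chi(R)$.

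On the other hand, $\partial R$ is the split union of $\partial\Sigma$ and an unknot. It therefore has a Seifert surface of Euler characteristic $\chi(\Sigma)+1=\chi(R)+2$. This contradicts Bennequin's inequality. ∎

## 5. A formula for sums of arbitrary tangles

From now on all contact tangles are transverse. Let $T$ be an oriented tangle, and let $\pi$ be the class of slopes separating its incoming ends from its outgoing ends. The dividing curve of a contact tangle of type $T$ has a slope $\rho\in\pi$.

Every $\rho\in\pi$ occurs. Indeed, we can choose the contact ball first and then approximate the strings by transverse ones relative to their ends.

A contact tangle is *optimal* if it maximizes $sl$ among those of the same type and slope, when glued to a fixed complementary contact tangle. Optimal tangles exist by Bennequin's inequality. By Lemma 2, optimality does not depend on the complement.

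For a neighbour $s$ of $\rho$, let $T(s)=N(T+[-s])$ be the closure of $T$ by the outer rational tangle of slope $s$. Define

$$\langle T,s\rangle_\rho=\text{the self-linking number of }T(s)\text{ with both halves optimal of slope }\rho.$$

We abbreviate $\langle[r],s\rangle_\rho$ to $\langle r,s\rangle_\rho$. These numbers are natural under mapping classes.

List the neighbours of $\rho$ as $(\nu_j)_{j\in\mathbb Z}$ in increasing cyclic order. Then

$$\langle\nu_i,\nu_j\rangle_\rho=i-j-2,\qquad\langle T,\nu_{j+1}\rangle_\rho=\langle T,\nu_j\rangle_\rho-1.\tag{5}$$

To see this, normalize $\rho=\infty$ and $\nu_j=j$. Two pages of the standard braid fibration form a convex sphere divided by the braid axis. After bending the strands near it, this sphere cuts the closed 2-braid $\sigma^i\sigma^{-j}$ into two contact tangles. The closed braid has $sl=i-j-2$. For $i=j$ it is a two-component unlink with maximal $sl$, so all these halves are optimal. This gives the first identity, and Lemma 2 then gives the second.

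Now let $L=N(T_1+\dots+T_n)$, and let $c=(\rho_k)$ be a configuration of denominator $t$. Choose $i\ne j$ such that $\rho_k=s_k+1/t$ with $s_k\in\mathbb Z$ for every $k\ne i,j$. If $t=0$, these $s_k$ may be any integers.

Put $e=\sum_{k\ne i,j}s_k$, so that $\rho_j=-e-\rho_i$. Choose a neighbour $s_i$ of $\rho_i$, and set $s_j=-e-s_i$. Then $N([s_1]+\dots+[s_n])$ is the two-component unlink. Define

$$V(c)=-2+\sum_k\bigl(\langle T_k,s_k\rangle_{\rho_k}+2\bigr).\tag{6}$$

**Theorem 4.** The number $V(c)$ is independent of the choices, and $\overline{sl}(L)=\max_cV(c)$.

*Proof.* Say that a transverse representative *realizes* $c$ if its $n$ tangles lie in disjoint balls with adapted boundaries of slopes $\rho_k$. We show that $V(c)$ is the largest $sl$ of a representative realizing $c$, and that every representative realizes some configuration.

**A realization has $sl\le V(c)$.** Using Lemma 2, replace each $T_k$ in turn by an optimal $[s_k]$. By (5), this lowers $sl$ by at most $\langle T_k,s_k\rangle_{\rho_k}+2$. The final link is a two-component unlink, so it has $sl\le-2$.

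**The value $V(c)$ is attained.** Start with the unlink $[s_i](s_i)$, with $sl=-2$, cut by an adapted sphere of slope $\rho_i$. Legendrian realize a curve $U$ of slope $\infty$ meeting the dividing curve minimally, in $2t$ points. If $t=0$, let it meet the dividing curve in two points. Replace the two hemispheres bounded by $U$ with families of nearby parallel pages, so that there are $n$ pages and the two large wedges have positions $i$ and $j$.

Each thin wedge contains $[0]$ and has slope $1/t$, by the slope computation below. The large wedges have slopes $\rho_i$ and $-\rho_i$. Changing the markings of the pages by half twists adds arbitrary integers of sum zero to the slopes of the tangles and of their dividing curves.

We thus obtain $N([s_1]+\dots+[s_n])$ with $sl=-2$, realizing $c$. Since $\rho_k\in\pi_k$, its orientations at the ends of the tangles agree with those of $L$, after possibly reversing both the link and the coorientation of $\xi$. Replacing each $[s_k]$ by an optimal $T_k$ gives $sl\ge V(c)$.

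**Every representative realizes a configuration.** The tangles of $L$ are separated by twice-punctured discs $D_1,\dots,D_n$ with a common unknotted boundary $U$. Choose a Legendrian representative of $U$, in its isotopy class in $S^3\setminus L$, with maximal $tb(U)=-t$. Make the discs into a book of adapted pages.

If $t=1$ and $L$ is parallel, both punctures of each page lie in the same region. Every rounded wedge then has slope $\infty$, which is the configuration of denominator 0.

In all other cases the pages are striped, with one puncture in each outermost region. For $t=1$ this follows from the signs of the punctures. For $t\ge2$, an unpunctured outermost region would destabilize $U$ in the complement of $L$, contradicting maximality. So there are exactly two outermost regions, and the chords are parallel.

It remains to compute the slopes. In the standard marking, the punctures of each page lie on the diameter with ends $x=0,t$. Consider the arc that joins the outermost marked points, passes through both punctures and crosses each chord once. It is obtained from that diameter by rotating a collar of $U$ through a real amount. Take this amount as the lift $p_k$.

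Follow a dividing curve on the rounded $k$th wedge, from the segment joining the punctures of $D_{k-1}$ to the corresponding segment of $D_k$. Its total angular displacement is

$$p_{k-1}+(\phi_k-\phi_{k-1}-1)-p_k=-a_k.$$

Since $\xi$ twists left-handedly along $U$, a displacement of $-t$ as $\phi$ increases is one right-handed half turn. The slope is therefore $a_k/t$. For two nearby parallel pages, (2) gives $a_k=1$, as used above.

By (2) and Proposition 3, the slopes $a_k/t$ form a configuration. ∎

## 6. Rational tangles

Fix a class $\pi$. Let $s,s'$ be consecutive neighbours of $\rho\in\pi$, in increasing cyclic order. They have exactly one other common neighbour $\rho'$. It belongs to $\pi$ and lies in the half-open arc $[s,s')$ of $\mathbb{RP}^1$.

We say that $\rho\to\rho'$ is a *step across* $[s,s')$. The reverse step is across $[s',s)$. The arcs of the steps from $\rho$ partition $\mathbb{RP}^1\setminus\{\rho\}$.

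**Lemma 5.** Let $\rho\to\rho'$ be a step across $[s,s')$, and let $r\notin\pi$ be a slope. Put $\varepsilon=1$ if $r\in[s,s')$, and $\varepsilon=0$ otherwise. Then

$$\langle r,s'\rangle_{\rho'}-\langle r,s'\rangle_\rho=2\varepsilon,\qquad\langle r,s\rangle_{\rho'}-\langle r,s\rangle_\rho=2\varepsilon-2.$$

*Proof.* We first show that every tangle $T$ with class $\pi$ satisfies

$$\langle T,s'\rangle_{\rho'}\ge\langle T,s'\rangle_\rho.\tag{7}$$

Normalize $(\rho,s,s',\rho')=(1,\infty,0,-1)$. Apply the construction in Theorem 4 to $N(T+[2]+[\infty])$, with $c=(1,1,-1)$ and $(s_1,s_2,s_3)=(\infty,0,\infty)$. By (5), $\langle2,0\rangle_1=-4$. So we get a realization with $sl=\langle T,\infty\rangle_1-2$.

The complement of its third ball is a contact tangle of type $T+[2]$ and slope 1. After untwisting, it has type $T$ and slope $-1$. Hence $\langle T,\infty\rangle_{-1}\ge\langle T,\infty\rangle_1-2$, which is (7) by (5).

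Now put $h(y)=\min\deg_vP([r](y))-1$. By MFW, $\langle r,y\rangle_\rho\le h(y)$ for every neighbour $y$ of $\rho$.

*Claim.* If $[s,s')$ is the arc at $\rho$ containing $r$, then $\langle r,y\rangle_\rho=h(y)$ for every neighbour $y\ne s'$ of $\rho$.

If $r=s$, the links $[r](y)$ are the closures of the braids $\sigma^q$. These have $h=q-2$ for $q\ne-1$, and $q=-1$ corresponds to $y=s'$. The claim then follows from (5).

Otherwise, fewer edges of the Farey tessellation separate $r$ from $\rho'$ than from $\rho$. By induction the claim holds at $\rho'$. Since $r\notin[s',s)$, it gives $h(s)=\langle r,s\rangle_{\rho'}$. Applying (7) to the reverse step,

$$h(s)=\langle r,s\rangle_{\rho'}\le\langle r,s\rangle_\rho\le h(s).$$

So equality holds throughout. By (5),

$$h(s')\ge\langle r,s'\rangle_{\rho'}=\langle r,s'\rangle_\rho+2.$$

Number the neighbours of $\rho$ so that $\nu_0=s$ and $\nu_1=s'$. Let $f_j(z)$ be the coefficient of $v^{\langle r,\nu_j\rangle_\rho+1}$ in $P([r](\nu_j))$. We have shown that $f_0\ne0$ and $f_1=0$. The skein relation gives $f_{j-1}-f_{j+1}=zf_j$. So every $f_j$ with $j\ne1$ is $f_0$ times a nonzero polynomial. This proves the claim.

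The two identities of the lemma are equivalent by (5). Reversing the step if necessary, we may assume $r\in[s,s')$. The claim at $\rho$ and at $\rho'$ then gives $\langle r,s\rangle_\rho=h(s)=\langle r,s\rangle_{\rho'}$, as required. ∎

## 7. Proof of Theorem B

For a non-integer rational $x\in\pi$, write $I(x)=[x^-,x^+)$. Let $\hat x$ be the other common neighbour of $x^-$ and $x^+$. Then $\hat x\to x$ is a step across $I(x)$. We call $\hat x$ the *parent* of $x$. Its denominator is smaller than that of $x$ by a positive even number.

The intervals of the children of $x$ partition $I(x)\setminus\{x\}$. So the slopes $x\in\pi_k$ with $r_k\in I(x)$ form a single line of descent, with increasing denominators. This line starts from a *root*, which is $\infty$ in the parallel case and $m_k$ in the antiparallel case.

Call a configuration *basic* if $t\le1$. Let $V_0$ be the maximum of $V$ over basic configurations.

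### Each resonance contributes 2

Let $c$ have $t\ge2$, and choose $i,j$ as in (6). Let $t'$ be the denominator of $\hat\rho_i$. Define a configuration $\hat c$ by replacing $\rho_i,\rho_j$ with their parents, and every other $s_k+1/t$ with $s_k+1/t'$.

Evaluate (6) for both $c$ and $\hat c$ using $s_i=\rho_i^-$ and $s_j=\rho_j^+$. For $k\ne i,j$, the steps from $s_k+1/t'$ to $s_k+1/t$ cross the nested intervals $I(s_k+1/u)$, where $u=t'+2,t'+4,\dots,t$. Each has left endpoint $s_k$. Lemma 5 gives

$$V(c)-V(\hat c)=(2\varepsilon_i-2)+2\varepsilon_j+\sum_{k\ne i,j}\sum_u(2\varepsilon_{k,u}-2),$$

where each $\varepsilon$ records whether the tangle's slope lies in the interval crossed. This difference is 2 if $c$ is resonant, and at most 0 otherwise. Iterating, $V(c)\le V_0+2g(L)$ for every $c$.

Suppose $g(L)>0$, and take a resonant $c$ of largest denominator. Its non-basic ancestors are resonant, because the intervals are nested.

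These ancestors, together with $c$, include every resonant configuration $c'$. Indeed, the $i$th slope of $c'$ is $\rho_i$ or an ancestor of it. So $c$ or one of its ancestors has the same denominator as $c'$, and a resonant configuration is determined by its denominator.

The basic ancestor of $c$ consists of the roots. We check next that this configuration attains $V_0$. It follows that

$$\overline{sl}(L)=V_0+2g(L).\tag{8}$$

### The basic configurations

In the parallel case the roots form the only basic configuration, and

$$V_0=-2+\sum_k\bigl(\langle r_k,0\rangle_\infty+2\bigr).\tag{9}$$

In the antiparallel case a basic configuration is a tuple of integers $u_k\equiv m_k\pmod2$ with sum $n-2$. Such tuples exist, because configurations exist by Theorem 4 and each has a basic ancestor. Taking $s_i=s_j=\infty$ in (6) and using (5), we get $V=\sum_k(\langle r_k,\infty\rangle_{u_k}+1)$.

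The step $u\to u+2$ is across $[u+1,\infty)$. So Lemma 5 gives

$$\langle r_k,\infty\rangle_u=\langle r_k,\infty\rangle_{m_k}-\max(0,m_k-u).$$

Therefore

$$V_0=\sum_k\bigl(\langle r_k,\infty\rangle_{m_k}+1\bigr)-\max(0,m-n+2).\tag{10}$$

If the roots $(m_k)$ form a configuration, they attain this value. This completes the proof of (8).

### Adding the mirror image

By (5), the sum

$$Q_k(\rho)=\langle r_k,s\rangle_\rho+\langle-r_k,-s\rangle_{-\rho}$$

does not depend on the neighbour $s$ of $\rho$. It equals $-4$ when $r_k$ is a neighbour of $\rho$.

By Lemma 5, $Q_k$ increases by 2 along a step $\hat x\to x$ with $x^-<r_k<x^+$. Exactly $\delta_k$ such steps lead from the root to a neighbour of $r_k$. Hence $Q_k=-4-2\delta_k$ at the root.

Let $V_0^*$ be the basic maximum for $L^*$. In the parallel case, (9) gives

$$-\tfrac12(V_0+V_0^*)=2+\sum\delta_k.$$

In the antiparallel case, (10) gives

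$$-\tfrac12(V_0+V_0^*)=n+\sum\delta_k+\tfrac12\max(0,|m|-n+2).$$

Combining these with (8) and (1) proves Theorem B. ∎

## 8. Proof of Corollary C

The link is antiparallel, with $n=\kappa+2$. The two parallel strips have slopes $-1/\mu$ and $1/(\mu+1)$. For both, $\pi_k$ is the class of 0 and $m_k=\delta_k=0$. The other strips have slopes $1/(2\alpha_j)$, with the class of 1, $m_k=1$ and $\delta_k=\alpha_j-1$. Thus $m=n-2>0$.

A resonance for $L^*$ would make its roots a configuration, which requires $-m=n-2$. So $g(L^*)=0$, and Theorem B gives

$$b(L)=2+\sum\alpha_j-g(L).$$

The slopes $x$ in the class of 0 for which $I(x)$ contains $-1/\mu$, respectively $1/(\mu+1)$, are

$$-\frac{2p}{2p\mu+1}\quad(p\ge1),\qquad\frac{2q}{2q(\mu+1)-1}\quad(q\ge1).$$

Since $\mu\ge2$, none of these has numerator congruent to 1 modulo its denominator. So in a resonant configuration all the other slopes equal $1/t$, and these two sum to zero. This forces $p=q=1$ and $t=2\mu+1$.

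The remaining condition is $1/(2\alpha_j)\in I(1/t)=[0,1/(2\mu))$ for every $j$. Hence $g(L)=1$ if $\min\alpha_j>\mu$, and $g(L)=0$ otherwise. ∎
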